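\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\T}{\mathsf{T}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\cdh}{\mathrm{cdh}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\perf}{\mathrm{perf}}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Exc}{Exc}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\lct}{lct}

\theoremstyle{plain}
\newtheorem*{theoUn}{Theorem}
\newtheorem*{corUn}{Corollary}
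\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ques}[thm]{Question}

\title[Cohomological cdh-descent for complete intersections]{Cohomological cdh-descent for complete intersections in positive characteristic via relatively perfect arcs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove relative Kawamata--Viehweg vanishing for log resolutions of klt pairs on smooth varieties, in every positive characteristic and every dimension. We deduce that canonical local complete intersections have rational singularities, and that semi-log canonical ones are Du Bois, whenever they have suitable embedded resolutions. Granting resolution of singularities, the structure sheaf of a reduced local complete intersection satisfies cohomological $\cdh$-descent exactly when the singularities are semi-log canonical. We also obtain Kawamata--Viehweg vanishing in degrees at most $n$ on smooth modifications of $\PP^n$. The place of Hodge theory is taken by a Hartogs theorem on relatively perfect arc spaces.
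\end{abstract}

\maketitle

\section{Introduction}

Huber and Kelly \cite{HK} described the $\cdh$-sheafification of functions and differential forms in positive characteristic. This paper is about the higher cohomology of these sheaves on singular varieties, for functions and for forms of top degree.

\subsection*{Programme}

By \cite[\S6.1]{HK}, the sheaf $\OO_\cdh$ agrees with $\OO$ on a variety exactly when the variety is seminormal. The cohomological version of this condition asks that
\[ H^i(U,\OO)\to H^i_\cdh(U,\OO) \]
be bijective for all $i$ and all open subsets $U$. In characteristic zero it defines Du Bois singularities, and there it is governed by discrepancies. Log canonical singularities are Du Bois \cite{KK}, just as canonical singularities are rational \cite{Elk}. The proofs rest on Hodge theory, through vanishing theorems of Kodaira type.

In characteristic $p$ these vanishing theorems fail, and even terminal singularities need not be rational \cite{Tot}. One can turn to $F$-singularities, as proposed in \cite[\S7.2]{HK}. But this leaves out the cone over a supersingular elliptic curve, and the canonical cones over Fermat hypersurfaces of degree $p+1$. We show that for local complete intersections the characteristic zero picture survives, with no condition on Frobenius, on $p$ or on the dimension.

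\subsection*{Results}

We work over an algebraically closed field $k$ of characteristic $p>0$. The case of a perfect field follows by base change. Everything is deduced from one vanishing theorem.

\begin{theoUn}[Theorem~\ref{thm:local}]
Let $\pi\colon A'\to A$ be a projective birational morphism of smooth varieties. Let $\Theta$ be an effective $\Q$-divisor on $A'$ such that $\Supp\Theta\cup\Exc\pi$ has simple normal crossings, $-\Theta$ is $\pi$-nef, and $\fl\Theta\le K_{A'/A}$. Then
\[ R\pi_*\OO_{A'}(\fl\Theta)=\OO_A=R\pi_*\OO_{A'}(K_{A'/A}-\fl\Theta). \]
\end{theoUn}

For $\Theta=\pi^*\Delta$, the inequality says that $(A,\Delta)$ is klt, and the second equality is the local vanishing theorem for its multiplier ideal. Without the inequality, local vanishing fails already on $\A^3$, see Remark~\ref{rem:sharp}.

\begin{theoUn}[Theorem~\ref{thm:lci}]
Let $X$ be a reduced local complete intersection in a smooth variety $A$, and let $\pi\colon A'\to A$ be a log resolution of $(A,X)$.
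\begin{enumerate}
\item If $X$ is semi-log canonical, then $\OO_X=R\pi_*\OO_{\pi^{-1}(X)_\red}$.
\item If $X$ is canonical and $\pi$ is strict (Definition~\ref{defn:res}), then every resolution $g\colon Y\to X$ satisfies $Rg_*\OO_Y=\OO_X$ and $Rg_*\omega_Y=\omega_X$.
\end{enumerate}
\end{theoUn}

In characteristic zero, the conclusion of (1) is Schwede's criterion for Du Bois singularities \cite{Sch}. Part (2) is Elkik's theorem together with Grauert--Riemenschneider vanishing. There is also a global statement.

\begin{theoUn}[Theorem~\ref{thm:proj}]
Let $\pi\colon Y\to\PP^n$ be projective and birational with $Y$ smooth, and let $H$ be the pullback of a hyperplane. Let $\Theta\ge0$ be a $\Q$-divisor such that $\Supp\Theta\cup\Exc\pi$ has simple normal crossings and $dH-\Theta$ is nef for some rational $d\ge0$. Then
\[ H^i(Y,\OO_Y(\fl\Theta-jH))=0 \]
for all $i$ and all integers $j$ with $d<j\le n$.
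\end{theoUn}

These three theorems are unconditional statements about a given resolution. To translate them into $\cdh$-cohomology we write (RS) for resolution and principalisation over $k$ in Hironaka's strong form. We do not prove (RS). A formal proof of resolution and principalisation in positive characteristic has been announced, see the accounts in \cite{JS} and \cite{Zha}. Nothing here relies on that announcement.

\begin{corUn}[Corollaries~\ref{cor:cdh} and~\ref{cor:CW}]
Assume \textup{(RS)}.
\begin{enumerate}
\item On a reduced local complete intersection $X$, the sheaf $\OO$ satisfies cohomological $\cdh$-descent if and only if $X$ is semi-log canonical.
\item If $X$ is a canonical local complete intersection of dimension $d$, then $H^i_\cdh(X,\Omega^d)=H^i(X,\omega_X)$ for all $i$.
\item If $Z\subset\PP^n$ is cut out by forms whose degrees add up to at most $n$, then $R\Gamma_\cdh(Z,\OO)=k$, whatever the singularities of $Z$.
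\end{enumerate}
\end{corUn}

\subsection*{Main tool}

Functions in the $\cdh$-topology can be tested on discrete valuation rings \cite[\S6.1]{HK}. We show that cohomology classes on smooth varieties can be tested on objects that are one-dimensional in a weaker sense: schemes with a $p$-basis of one element. We call them \emph{$p$-curves}. Every scheme $Z$ receives a universal $p$-curve $\T Z$, which is a twisted and partly perfected form of its arc space. Iterating gives a simplicial scheme $\T^{\bullet+1}Z$. We prove three facts about it.

First, the cohomology of $\OO$ on a smooth variety injects into that of $\T^{\bullet+1}Z$. Secondly, a class on a modification of $X$ can be pulled back to the arcs of $X$ that do not lie in the centre. Thirdly, for a canonical complete intersection the remaining arcs can be removed without changing cohomology.

Together these say that a class on a resolution cannot distinguish two lifts of a map to $X$ (Theorem~\ref{thm:lift}). The vanishing theorem follows by applying this to a root of unity acting on the hypersurface $f=u_1^m+\dots+u_{m-1}^m$.

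\subsection*{Earlier work}

The case $\Theta=0$ of the vanishing theorem is due to Chatzistamatiou and R\"ulling \cite{CR}, and it starts our induction. Ishii \cite{Ish} proves relative Kawamata--Viehweg vanishing for certain sequences of blow-ups of points. Klt threefolds are rational if $p>5$ \cite{HW,ABL}. Grauert--Riemenschneider vanishing holds for strongly $F$-regular threefolds \cite{BKR}, and for normal $F$-pure threefolds if $p>5$ \cite{Kaw}. Part (3) of the corollary corresponds to the first step of the Hodge type bounds of \cite{DD,ENS} in characteristic zero. For Witt vector cohomology modulo torsion, compare \cite{BBE}.

The link between jets and rational singularities of complete intersections was found by Musta\c{t}\u{a} \cite{Mus}, whose proof uses Elkik's theorem. We use the characteristic-free jet estimates of Zhu \cite{Zhu} and Ishii--Reguera \cite{IR}. The functor $\T$ is Kato's relative perfection \cite{Kat}. Splitting by the trace of a perfect complex is a known device, see \cite{Bha}, and so is the use of Euler characteristics as an index \cite{ELW}. Lemma~\ref{lem:vdP} is a form of van der Put's acyclicity of the disc \cite{Put}.

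\subsection*{Outline of the paper}

Section~\ref{sec:basics} introduces $p$-curves and the arc complex, and proves two results on valuation rings. Section~\ref{sec:inj} shows by means of a Riemann--Zariski space that the arc complex detects cohomology. Section~\ref{sec:descent} contains the Hartogs theorem and the comparison of lifts. The vanishing theorem is proved in Section~\ref{sec:vanishing}, and applied to complete intersections and projective space in Section~\ref{sec:special}. Section~\ref{sec:future} lists some open questions.

\section{Commutative algebra and general definitions}\label{sec:basics}

\subsection{Notation}

All schemes are separated over $\F_p$, and varieties are integral. The letter $q$ denotes a power of $p$, and $R^q$ is the ring of $q$-th powers in $R$. For $Z$ of finite type over $k$, the jet scheme $J_{q-1}Z$ parametrises maps $\Spec k[\epsilon]/\epsilon^q\to Z$. We use the following two results.

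\begin{thm}[{\cite[Thm.~1]{CR}}]\label{thm:CR}
Let $Y_1,Y_2$ be smooth varieties that are proper over a variety $X$ and birational over $X$. Then the higher direct images on $X$ of $\OO_{Y_1}$ and $\OO_{Y_2}$ are isomorphic.
\end{thm}

\begin{thm}[{\cite[Thm.~B]{Zhu}}]\label{thm:Zhu}
Let $f\neq0$ be a function on a smooth variety $A$. For $0\le e\le q$, the jets in $J_{q-1}A$ along which $f$ has order at least $e$ form a set of codimension at least $e\cdot\lct(f)$.
\end{thm}

The log canonical threshold $\lct(f)$ is positive \cite[\S3]{Zhu}, and it can be read off from any log resolution.

\subsection{$p$-curves}

\begin{defn}
A \emph{parameter} on a scheme $S$ is a function $t$ such that every local section of $\OO_S$ is uniquely of the form $\sum_{i<p}g_i^pt^i$. A \emph{$p$-curve} is a scheme admitting a parameter. Morphisms of $p$-curves need not respect parameters.
\end{defn}

A $p$-curve is reduced, and its Frobenius is faithfully flat. Recall that a morphism is \emph{relatively perfect} if its relative Frobenius is an isomorphism. This is stable under composition and base change. If $t$ is a parameter on $S$, then $S'\to S$ is relatively perfect if and only if $t$ is a parameter on $S'$.

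Fix a parameter $t$. Every section is uniquely of the form $g=\sum_{i<q}g_i^qt^i$. The rule $g\mapsto\sum g_i^q(t+\epsilon)^i$ modulo $\epsilon^q$ is a ring homomorphism, compatibly for all $q$. This gives the \emph{Taylor map}
\[ \theta\colon\OO_S\to\OO_S[[\epsilon]],\qquad\theta(g)=\sum_j\partial_j(g)\,\epsilon^j . \]
For $i,j<q$ we have
\begin{equation}\label{eq:hasse}
\partial_jg=\sum_{i<q}\binom ij g_i^qt^{i-j},\qquad g_i^q=\sum_{j<q}\binom ji(-t)^{j-i}\partial_jg .
\end{equation}
The \emph{order} $\ord_s g$ at a point $s$ is the order of the image $\theta_s(g)\in\kappa(s)[[\epsilon]]$.

\begin{lemma}\label{lem:order}
Let $(S',t')\to(S,t)$ be a morphism of $p$-curves with $s'\mapsto s$, and let $g\in\OO(S)$.
\begin{enumerate}
\item The series $\theta'_{s'}(g)$ is obtained from $\theta_s(g)$ by substituting $\theta'_{s'}(t)-t(s)$ for $\epsilon$.
\item Finiteness of $\ord_sg$ is independent of the parameter. If $\ord_{s'}g$ is finite, then so is $\ord_sg$.
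\item If $g$ has finite order at every point, it is a non-zero-divisor.
\end{enumerate}
\end{lemma}

\begin{proof}
Modulo $\epsilon^q$ both series in (1) equal $\sum g_i(s)^q\theta'_{s'}(t)^i$. Part (2) follows from (1). If $gh=0$ in (3), then $\theta_s(h)=0$ for all $s$. So $h$ vanishes at every point of the reduced scheme $S$.
\end{proof}

\subsection{Relatively perfect arcs}

For a scheme $Z$, let $\T_qZ$ be the scheme over $\A^1=\Spec\F_p[t]$ that represents
\[ R\mapsto Z\bigl(R[\tau]/(\tau^q-t)\bigr). \]
It is a Weil restriction along a finite flat universal homeomorphism. Hence it is affine if $Z$ is, and its formation commutes with open immersions. Taking $p$-th powers gives affine morphisms $\T_{pq}Z\to\T_qZ$, and $\T_1Z=Z\times\A^1$. Put $\T Z=\varprojlim_q\T_qZ$.

This is the relative perfection of $Z\times\A^1$ over $\A^1$ \cite[\S1]{Kat}. That is, $t$ is a parameter on $\T Z$, and for every $p$-curve $(S,t)$ each morphism $S\to Z$ lifts uniquely to a morphism $S\to\T Z$ respecting the parameters. The projection $\T Z\to Z$ is affine. The functor $\T$ commutes with open immersions and with cofiltered limits of affine schemes.

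\begin{lemma}\label{lem:T}\
\begin{enumerate}
\item Let $Z$ be of finite type over $k$. The closed fibres of $\T_qZ\to\A^1_k$ are isomorphic to $J_{q-1}Z$. For $g\in\OO(Z)$ and $j<q$, the function $\partial_jg$ comes from $\T_qZ$. On each closed fibre it is the $q$-th power of the $j$-th coefficient of $g$ along the jet.
\item Let $x$ be the coordinate of an affine line. Then $(x,\partial_1x,\dots,\partial_ex)\colon\T\A^1\to\A^{e+1}$ is flat.
\item If $(S,t)$ is a $p$-curve, then $\T S=S\times_{t,\A^1,x}\T\A^1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) As $k$ is perfect, $\T_qZ$ is the Weil restriction of $Z\times_k\A^1_k$ along $\tau\mapsto\tau^q$. Over a closed point, $k[\tau]/(\tau^q-t)=k[\epsilon]/\epsilon^q$ with $\epsilon=\tau-t^{1/q}$. If the universal point sends $g$ to $\sum g_i\tau^i$, then $g$ pulls back to $\sum g_i^qt^i$. Now use \eqref{eq:hasse}.

(2) The scheme $\T_q\A^1$ is the affine space with coordinates $t,x_0,\dots,x_{q-1}$. By \eqref{eq:hasse}, the map $(t,\partial_0x,\dots,\partial_{q-1}x)$ is $x_i\mapsto x_i^q$ followed by an automorphism. So it is flat. Project and pass to the limit.

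(3) The fibre product is relatively perfect over $\T\A^1$, so it is a $p$-curve. It has the universal property of $\T S$.
\end{proof}

The universal property makes $\T$ a comonad. So we have a simplicial scheme $B_\bullet Z$ over $Z$, with $B_nZ=\T^{n+1}Z$.

\begin{defn}
The \emph{arc complex} $\cR_Z$ is the complex of quasi-coherent $\OO_Z$-modules given by the direct images of the $\OO_{B_nZ}$. Thus $H^i(Z,\cR_Z)=H^i(B_\bullet Z,\OO)$. For a ring $R$ we write $\cR(R)$ for its sections over $\Spec R$, and $C^j(R)$ for the $j$-th cohomology of the cone of $R\to\cR(R)$.
\end{defn}

The functors $C^j$ commute with filtered colimits of rings. They vanish on affine $p$-curves $S$, because a parameter gives a coalgebra structure $S\to\T S$, and hence an extra degeneracy of $B_\bullet S\to S$.

\subsection{Valuation rings}

We call a field $L$ \emph{special} if $[L:L^p]\le p$ and $L$ has no non-trivial finite extension of degree prime to $p$. Over such a field every polynomial of degree less than $p$ splits, and every element has roots of all orders prime to $p$.

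\begin{lemma}\label{lem:mono}
Let $V$ be a valuation ring of an imperfect special field $L$. For every finite set $\Sigma\subset V$ and every $q\ge p$ there is $t\in V\setminus L^p$ with $\Sigma\subset V^q[t]$.
\end{lemma}

\begin{proof}
Every element of $L\setminus L^p$ is a parameter on $L$. Let $v$ be the valuation and $\Gamma$ the value group, which is uniquely divisible by all integers prime to $p$.

Suppose first that $\Gamma\ne p\Gamma$. Choose $t_0$ with $v(t_0)\notin p\Gamma$, and call the elements $c^qt_0^i$ monomials. The non-zero terms of an expansion $\sum_{i<q}c_i^qt_0^i$ have distinct values. So every element of $V$ is a sum of monomials in $V$, and every value is the value of a monomial. We may assume that $\Sigma$ is a non-empty set of monomials outside $L^q$. Their smallest value is positive and not in $q\Gamma$. Write it as $p^a\gamma$ with $\gamma\notin p\Gamma$, and take a monomial $t$ of value $\gamma/(q+1)$. The exponent of $t_0$ in $t$ is prime to $p$, so each $x\in\Sigma$ equals $c^qt^i$ with $0\le i<q$. As $v(t^i)\le v(x)$, we have $c\in V$.

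Now suppose $\Gamma=p\Gamma$, and put
\[ \p=\{a\in V: V\ne V^p+aV\}. \]
This set contains $0$, and its complement is closed under taking divisors. The complement is also multiplicative. Indeed, for $a,b\notin\p$ write $aV=a_0^pV$; then $V=V^p+a_0^p(V^p+bV)=V^p+abV$. So $\p$ is a prime ideal. For $a\notin\p$, Frobenius is surjective on $V/a$, and hence $V=V^q+aV$.

Assume that $V/\p$ is perfect. Then $\Sigma\subset V^q+\p$. As $\Gamma=q\Gamma$, there is $a\in\p$ with $\Sigma\subset V^q+a^qV$. Choose $t\in V$ outside $V^p+aV$. In multiplicative notation, $|t-b|\ge|a|\max(1,|b|)$ for all $b\in L^p$. A polynomial $P$ of degree less than $p$ over $L^p$ splits, so $|P(t)|$ is at least $|a|^{p-1}$ times its Gauss norm. This gives $a^{p-1}V\subset V^p[t]$. If $a^{q-1}V\subset V^q[t]$, then applying Frobenius gives
\[ a^{pq-1}V\subset a^{pq-p}V^p[t]\subset V^{pq}[t]. \]
So $a^{q-1}V\subset V^q[t]$ for all $q$, and $\Sigma\subset V^q[t]$.

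Finally assume that $V/\p$ is not perfect. Choose $t_0\in V$ that is not a $p$-th power in $\kappa(\p)$. Then $1,\dots,t_0^{q-1}$ are linearly independent over $\kappa(\p)^q$, so $V_\p=V_\p^q[t_0]$. Hence there is $a\notin\p$ with $a\,\partial_jx\in V$ for all $x\in\Sigma$ and $j<q$. Write $t_0=c^q+a^qt$ with $c,t\in V$. Changing the parameter from $t_0$ to $t$ multiplies $\partial_j$ by $a^{qj}$ for $j<q$. So all these derivatives of $x$ now lie in $V$, and $x\in V^q[t]$ by \eqref{eq:hasse}.
\end{proof}

\begin{prop}\label{prop:val}
If $V$ is a valuation ring of a special field $L$, then $C^j(V)=0$ for all $j$.
\end{prop}

\begin{proof}
If $V$ is perfect, it is a retract of the $p$-curve $V[t]$. Otherwise let $V^*\subset L^*$ be the ultrapowers for a non-principal ultrafilter on $\mathbb N$. The ring $V^*$ is a filtered colimit of powers of $V$, each of which retracts onto $V$. Hence $C^j(V)\to C^j(V^*)$ is injective.

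Let $\Sigma\subset V^*$ be finite, represented by sets $\Sigma_n\subset V$. Choose $t_n\in V\setminus L^p$ with $\Sigma_n\subset V^{p^n}[t_n]$. Then $t=(t_n)$ is a parameter on $L^*$, and
\[ \Sigma\subset S:=\bigcap_q\,(V^*)^q[t]. \]
Let $x\in S$, and write $x=\sum_{i<p}x_i^pt^i$ in $L^*$. Comparing with the expansion of $x$ over $(V^*)^{pq}$ shows $x_i\in(V^*)^q[t]$ for every $q$. So $t$ is a parameter on $S$. Thus every finitely generated subring of $V^*$ lies in a subring on which $C^j$ vanishes, and $C^j(V^*)=0$.
\end{proof}

\subsection{Modifications}

Let $f$ be a non-zero-divisor on a quasi-compact scheme $S$. An \emph{$f$-modification} is a proper morphism $S'\to S$ which is an isomorphism over $S[1/f]$, and such that $f$ is a non-zero-divisor on $S'$. These form a cofiltered system. Blow-ups of ideals of finite type containing a power of $f$ are cofinal in it \cite[Tag 081T]{Stacks}. Put
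\[ \Phi(S)=\varinjlim_{S'}R\Gamma(S',\OO). \]
By taking strict transforms, $\Phi$ is functorial for all morphisms under which $f$ remains a non-zero-divisor.

\begin{lemma}\label{lem:vdP}
Let $V$ be a valuation ring with algebraically closed fraction field $K$, and let $f\in V[x]$ be monic. Then $\Phi(V[x])=V[x]$.
\end{lemma}

\begin{proof}
Let $Y\to\A^1_V$ be an $f$-modification. It is integral and flat over $V$, so it is finitely presented with one-dimensional fibres. Hence $H^i(Y,\OO)=0$ for $i\ge2$. Also $H^0(Y,\OO)=V[x]$ by normality.

The zero locus of $f$ is closed in $\PP^1_V$, so $Y$ extends trivially to $g\colon\bar Y\to\PP^1_V$. The sheaf $R^1g_*\OO$ is supported on that locus. By the Leray spectral sequence, $H^1(\bar Y,\OO)\to H^1(Y,\OO)$ is surjective.

The generic fibre of $\bar Y$ is $\PP^1_K$. By the stable modification theorem \cite[Thm.~1.5]{Tem}, there is a proper birational morphism $h\colon Y'\to\bar Y$ with $Y'$ a semistable curve over $V$. No base extension is needed, because $K$ is algebraically closed. The fibres of $Y'$ are connected of genus zero, so
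\[ H^1(\bar Y,h_*\OO_{Y'})\subset H^1(Y',\OO)=0 . \]
The algebra $h_*\OO_{Y'}$ is integral over $\OO_{\bar Y}$, and equal to it away from the zero locus of $f$. It is the filtered union of its finite subalgebras. So every class in $H^1(Y,\OO)$ dies on a finite $f$-modification of $Y$.
\end{proof}

\begin{prop}\label{prop:series}
Let $R=\prod_jV_j$ be a product of complete valuation rings of rank at most one with algebraically closed fraction fields. Let $f\in R[[\epsilon]]$ be a series whose coefficients of degree at most $e$ generate the unit ideal, for some $e$. Then $\Phi(R[[\epsilon]])=R[[\epsilon]]$.
\end{prop}

\begin{proof}
Apply Weierstrass preparation in each $V_j[[\epsilon]]$, and split $R$ into finitely many factors according to the degree. We may then assume that $f\in R[\epsilon]$ is monic, and that $R[\epsilon]/f^N=R[[\epsilon]]/f^N$ for all $N$.

The local rings of $R$ are localisations of ultraproducts of the $V_j$. So they are valuation rings with algebraically closed fraction fields. Since $\Phi$ commutes with localisation, Lemma~\ref{lem:vdP} gives $\Phi(R[\epsilon])=R[\epsilon]$.

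Ideals $I$ containing a power of $f$ correspond bijectively in $R[\epsilon]$ and $R[[\epsilon]]$. The graded rings $\bigoplus I^n/fI^n$ agree, so the blow-ups agree modulo $f$. Therefore $f$ acts invertibly on the cone of $R[[\epsilon]]\to\Phi(R[[\epsilon]])$. This cone vanishes after inverting $f$, so it is zero.
\end{proof}

\section{The arc complex and Riemann--Zariski spaces}\label{sec:inj}

The aim of this section is the following.

\begin{thm}\label{thm:inj}
If $Z$ is a smooth quasi-projective variety, then $H^i(Z,\OO)\to H^i(Z,\cR_Z)$ is injective for all $i$.
\end{thm}

\subsection{Generalities}

Let $L$ be a field containing $k(Z)$. An \emph{$L$-model} is a variety $Z'$, projective over $Z$, together with a dominant $Z$-morphism $\Spec L\to Z'$. The $L$-models form a cofiltered system. Its limit is the Riemann--Zariski space of $L$ over $Z$. Every element of $L$ defines a morphism to $\PP^1$ on some model, so the local rings of the limit are valuation rings of $L$.

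Call $L$ \emph{faithful} if $H^*(Z,\OO)\to H^*(Z',\OO)$ is injective for every $L$-model $Z'$. A filtered union of faithful fields is faithful.

\begin{lemma}\label{lem:trace}
Let $g\colon Z''\to Z'$ be a proper morphism to a variety such that $Rg_*\OO$ is perfect of rank prime to $p$. Then $\OO\to Rg_*\OO$ has a left inverse.
\end{lemma}

\begin{proof}
Put $P=Rg_*\OO$. Multiplication and trace give $P\to P^\vee\otimes^LP\to\OO$. The composite with the unit is the trace of the identity, which is the rank.
\end{proof}

In particular $k(Z)$ is faithful, because $Z$ is regular.

\subsection{Reduction to special fields}

\begin{lemma}\label{lem:step}
Let $L$ be faithful, and let $N$ be a projective $L$-scheme with $\chi(\OO_N)$ prime to $p$. Then some residue field of $N$ is faithful.
\end{lemma}

\begin{proof}
The Grothendieck group of coherent sheaves is generated by the structure sheaves of integral closed subschemes. So there is a minimal integral closed subscheme $N_0\subset N$ with $\chi(\OO_{N_0})$ prime to $p$. Every coherent sheaf supported on a proper closed subset of $N_0$ then has Euler characteristic divisible by $p$. Hence $\chi(\OO_{N'})$ is prime to $p$ for every projective birational morphism $N'\to N_0$ with $N'$ integral.

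Let $L'$ be the function field of $N_0\subset\PP^M_L$, and let $Z''$ be an $L'$-model. Take for $N'$ the closure of the image of $\Spec L'$ in $(\PP^M\times Z'')\times_Z\Spec L$. It is birational to $N_0$, and it defines an $L$-point of the Hilbert scheme of $\PP^M\times Z''$ over $Z$. The closure of this point is an $L$-model $Z'$.

The universal family $\mathcal N\to Z'$ is flat and projective, with Euler characteristic prime to $p$, and $\mathcal N$ maps to $Z''$ over $Z$. A class on $Z$ that dies on $Z''$ dies on $\mathcal N$. By Lemma~\ref{lem:trace} it dies on $Z'$, so it is zero.
\end{proof}

\begin{prop}\label{prop:special}
There is a faithful special field.
\end{prop}

\begin{proof}
Start with $L_0=k(Z)$. By Lemma~\ref{lem:step} and transfinite induction, there is a faithful extension $L_{n+1}$ of $L_n$ over which every projective $L_n$-scheme with $\chi(\OO)$ prime to $p$ has a point. The union $L$ is faithful, and every projective $L$-scheme with $\chi(\OO)$ prime to $p$ has an $L$-point.

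In particular $L$ has no non-trivial extension of degree prime to $p$. Suppose that $a,b\in L$ are $p$-independent. The hypersurface
\[ u_0^p+au_1^p+\dots+a^{p-1}u_{p-1}^p=bu_p^p \]
in $\PP^p_L$ has $\chi(\OO)=1$ and no $L$-point. This is impossible, so $[L:L^p]\le p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:inj}]
Let $L$ be faithful and special. Consider the cones of $\OO_{Z'}\to\cR_{Z'}$ on the $L$-models, and their colimit on the Riemann--Zariski space. At a point with local ring $V$, the cohomology of its stalk is $C^*(V)$. This vanishes by Proposition~\ref{prop:val}. Cohomology commutes with this limit of spectral spaces \cite[Tag 0A37]{Stacks}, so
\[ \varinjlim_{Z'}H^i(Z',\OO)=\varinjlim_{Z'}H^i(Z',\cR_{Z'}). \]
The group $H^i(Z,\OO)$ injects into the left side, and its map to the right side factors through $H^i(Z,\cR_Z)$.
\end{proof}

\section{Descent properties of the arc complex}\label{sec:descent}

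Let $X$ be of finite type over $k$, and let $f\in\OO(X)$ be a non-zero-divisor. For a $p$-curve $S$ over $X$, let $S^\circ$ be the open subset on which $f$ has finite order. By Lemma~\ref{lem:order}, this is functorial for all $X$-morphisms. So we have an open simplicial subscheme $B^\circ_\bullet X\subset B_\bullet X$.

\subsection{A Hartogs theorem}

\begin{defn}
The pair $(X,f)$ has \emph{property} (J) if $X$ is a local complete intersection of pure dimension $d$, and there is $\delta>0$ such that
\[ \dim\{\gamma\in J_{q-1}X:\ord_\gamma f\ge e\}\le qd-\delta e \]
for all $q$ and all $0\le e\le q$.
\end{defn}

By Theorem~\ref{thm:Zhu}, this holds whenever $X$ is smooth.

\begin{prop}\label{prop:hartogs}
If $(X,f)$ has property \textup{(J)}, then $H^i(X,\cR_X)=H^i(B^\circ_\bullet X,\OO)$ for all $i$.
\end{prop}

\begin{proof}
We consider closed subsets $W$ defined by finitely many functions. Say that $W$ has depth at least $N$ if the local cohomology sheaves $\mathcal H^j_W(\OO)$ vanish for $j<N$. This condition passes to flat pullbacks, to smaller closed subsets and to finite unions. It also passes to limits along affine transition maps.

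Let $W_{n,e}\subset B_nX$ be the zero locus of $\partial_0f,\dots,\partial_{e-1}f$. We claim that for fixed $n$ its depth tends to infinity with $e$.

Let $n=0$ and $q\ge e$. Locally $X$ is cut out by $c$ equations in a smooth variety of dimension $d+c$. So $\T_qX$ is locally cut out by $qc$ equations in a smooth variety of dimension $q(d+c)+1$. By Lemma~\ref{lem:T}(1) and (J), its dimension is at most $qd+1$. Hence it is Cohen--Macaulay of pure dimension $qd+1$. Again by (J), the zero locus of $\partial_0f,\dots,\partial_{e-1}f$ on it has codimension at least $\delta e$. Passing to the limit, $W_{0,e}$ has depth at least $\delta e$.

Now let $n>0$, and let $t$ be the parameter of $B_{n-1}X$. By Lemma~\ref{lem:T}(2) and (3), the morphism
\[ B_nX\to B_{n-1}X\times\A^e \]
given by the projection and $\partial_1t,\dots,\partial_et$ is flat. Here the derivatives are those of $B_nX$. By Lemma~\ref{lem:order}(1), the set $W_{n,e^2}$ lies in the union of the preimages of $W_{n-1,e}\times\A^e$ and $B_{n-1}X\times\{0\}$. The second of these has depth at least $e$. The claim follows by induction.

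So for fixed $n$ and $i$, the map $H^i(B_nX,\OO)\to H^i(B_nX\setminus W_{n,e},\OO)$ is bijective for all large $e$. These open sets exhaust $B_n^\circ X$. Hence $R\Gamma(B_nX,\OO)=R\Gamma(B_n^\circ X,\OO)$ for every $n$, and we conclude by totalising.
\end{proof}

\subsection{Pulling back from modifications}

Let $\cC$ be the category of affine $p$-curves $S$ over $X$ with $S=S^\circ$, and all $X$-morphisms. We bound cardinalities by an uncountable strong limit cardinal larger than $|k|$. By Lemma~\ref{lem:order}(3), $\Phi$ is a presheaf on $\cC$. We view it as taking values in the derived $\infty$-category of $k$.

\begin{prop}\label{prop:retract}
The map of presheaves $\OO\to\Phi$ on $\cC$ has a left inverse $\nu$.
\end{prop}

\begin{proof}
We define a topology on $\cC$. A cover of $S$ is a finite family of relatively perfect morphisms whose disjoint union is a cover in the arc-topology of \cite{BM}. The latter means that maps to $S$ from spectra of valuation rings of rank at most one lift after an extension. Covers are stable under composition and under base change in $\cC$, and they include Zariski covers.

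The presheaf $\OO$ is a sheaf of complexes for this topology. Indeed, let $R\to R'$ be the ring map of a cover. The map $R\to R_\perf$ is faithfully flat, and $R'\otimes_RR_\perf=R'_\perf$. So it suffices that the Amitsur complex of $R_\perf\to R'_\perf$ is exact. This is arc-descent for perfect rings \cite[Prop.~8.10]{BS}.

Next we show that $\OO\to\Phi$ is locally an isomorphism. Let $\Spec R\in\cC$ have parameter $t$. Choose maps $R\to V_j$ to complete valuation rings of rank at most one with algebraically closed fraction fields, representing all valuations of rank at most one on $R$. Put $R_1=\prod V_j$, a perfect ring, and consider
\[ R\xrightarrow{\theta}R[[\epsilon]]\to R_1[[\epsilon]]. \]
The image $t+\epsilon$ of $t$ is a parameter on $R_1[[\epsilon]]$, so this map is relatively perfect. It is a cover, because every $R\to V_j$ factors through it. By quasi-compactness, finitely many of the $\partial_jf$ generate the unit ideal of $R$. So Proposition~\ref{prop:series} gives $\Phi(R_1[[\epsilon]])=R_1[[\epsilon]]$.

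The cone of $\OO\to\Phi$ is therefore bounded below with locally vanishing cohomology. Thus $\OO$ is the sheafification of $\Phi$, and we let $\nu$ be the sheafification map.
\end{proof}

\subsection{Independence of lifts}

\begin{thm}\label{thm:lift}
Suppose that $(X,f)$ has property \textup{(J)}, and let $\rho\colon Y\to X$ be an $f$-modification with $Y$ smooth. Let $Z$ be smooth and quasi-projective, and let $\sigma_1,\sigma_2\colon Z\to Y$ satisfy $\rho\sigma_1=\rho\sigma_2$. Then
\[ \sigma_1^*=\sigma_2^*\colon H^i(Y,\OO)\to H^i(Z,\OO). \]
\end{thm}

\begin{proof}
For $S\in\cC$, the closure of $S[1/f]$ in $S\times_XY$ is an $f$-modification of $S$ that maps to $Y$. This gives maps
\[ \lambda_S\colon R\Gamma(Y,\OO)\to\Phi(S)\xrightarrow{\nu}\OO(S), \]
natural in $S$. If $S\to X$ is given with a lift to $Y$, this closure is the graph of the lift. Then $\lambda_S$ is the pullback along the lift, naturally in $S$ over $Y$.

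For any $p$-curve $U=U^\circ$ over $X$, Zariski descent identifies $R\Gamma(U,\OO)$ with the limit of the $\OO(S)$ over all $S\to U$ with $S\in\cC$. So the $\lambda_S$ define a map
\[ \lambda\colon H^i(Y,\OO)\to H^i(B^\circ_\bullet X,\OO), \]
whose composite with the restriction to $B^\circ_\bullet Y$ is the ordinary pullback.

By Proposition~\ref{prop:hartogs} for $X$ and for $Y$, we may erase the circles. Thus the image in $H^i(Y,\cR_Y)$ of any $\xi\in H^i(Y,\OO)$ is pulled back from $H^i(X,\cR_X)$. It follows that $\sigma_1^*\xi$ and $\sigma_2^*\xi$ agree in $H^i(Z,\cR_Z)$. They are equal by Theorem~\ref{thm:inj}.
\end{proof}

\section{Local vanishing}\label{sec:vanishing}

We will repeatedly use the following fact \cite{Gow}. Given a divisor with simple normal crossing support, successive blow-ups of intersections of two boundary components make the positive and negative parts of its pullback disjoint. These blow-ups preserve smoothness and simple normal crossings, and they are toric in local coordinates.

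\subsection{Removing one component}

\begin{prop}\label{prop:one}
Let $\pi\colon A'\to A$ be a projective birational morphism of smooth varieties, with $A$ affine. Let $f\in\OO(A)$ be non-zero, and let $m\ge3$ be prime to $p$. Put $\Theta=\frac1m\pi^*\Div f$ and $\cL=\OO_{A'}(\fl\Theta)$. Assume that $\Supp\Theta$ has simple normal crossings and contains $\Exc\pi$, and that $\fl\Theta\le K_{A'/A}$. If $E$ is a component of $\Theta$ with integral coefficient, then
\[ H^i(A',\cL)\to H^i(E,\cL|_E) \]
is zero for all $i$.
\end{prop}

\begin{proof}
Put $r=m-1$ and $g=u_1^m+\dots+u_r^m$. Consider the hypersurface
\[ X=\{f=g\}\subset A\times\A^r . \]

\emph{Step 1: $(X,f)$ has property \textup{(J)}.}
The inequality $\fl\Theta\le K_{A'/A}$ says that $\delta=\lct(f)-1/m$ is positive. Let $\gamma\in J_{q-1}A$, and let $a\le q$ be the order of $f(\gamma)$, with $a=q$ if $f(\gamma)=0$. We claim that the jets $u\in J_{q-1}\A^r$ with $g(u)=f(\gamma)$ have codimension at least $q-a/m$.

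Stratify these jets by their order $b\le q$. If $mb\ge q$, then $a=q$, and the codimension is at least $rb\ge q-q/m$. If $mb<q$, then $a\ge mb$. Write $u=\epsilon^bu'$, where $u'$ is a jet of $\A^r\setminus\{0\}$. The morphism $g$ is smooth there, and the equation prescribes $g(u')$ modulo $\epsilon^{q-mb}$. So the codimension is $rb+q-mb=q-b\ge q-a/m$. This proves the claim.

By Theorem~\ref{thm:Zhu}, the jets of $X$ with given $a$ have codimension at least $q+\delta a$ in $J_{q-1}(A\times\A^r)$. This is (J).

\emph{Step 2: a resolution of $X$.}
Let $N=A'\times\PP^{r-1}$, and let $M$ be the product of $A'$ with the blow-up of $\A^r$ at the origin. It is the total space of $\OO(-1)$ over $N$. Let $y$ be the tautological section of $\OO(-1)$ on $M$. Then $g=y^m\bar g$, where $\bar g$ is a section of $\OO(m)$ defining a smooth divisor $Q\subset\PP^{r-1}$.

The divisor of $fg$ on $M$ has simple normal crossing support. Blow up strata to obtain $M'\to M$ on which $\phi=f/g$ is a morphism to $\PP^1$. Put $Y=\phi^{-1}(1)$.

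The scaling action of $\Gm$ on $\A^r$ lifts to $M'$, and $\phi$ has weight $-m$. So the action map $\Gm\times Y\to M'$ is a base change of the $m$-th power map, and it is \'etale. Hence $Y$ is smooth and is transverse to every boundary component. The morphism $\rho\colon Y\to X$ is a $\mu_m$-equivariant $f$-modification.

\emph{Step 3: a divisor on $Y$.}
Let $a$ be the coefficient of $E$ in $\Theta$, and let $z$ be an equation of $E$ at its generic point. Put $N_0=E\times\PP^{r-1}$. Over the generic point of $N_0$, the modification $M'\to M$ is toric in $z$ and $y$, and $\phi$ is a unit times $w^m$, where $w=z^a/y$.

Since $\phi$ is a morphism, $M'$ contains the toric divisor $E'$ over $\{z=y=0\}$ on which $w$ has order zero. The generic fibre of $E'\to N_0$ is a projective line with coordinate $w$. Put $Z=Y\cap E'$. It is smooth and $\mu_m$-stable. As $\Gm\times Z\to E'$ is \'etale, every component of $Z$ dominates $N_0$. The projective morphism $h\colon Z\to N_0$ is generically \'etale of degree $m$. Finally $\rho(Z)$ lies in $\{u=0\}$, which $\mu_m$ fixes pointwise.

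\emph{Step 4: a splitting.}
Let $\psi\colon Y\to N$ be the projection, and let $\cM=\cL\boxtimes\OO(-r)$ on $N$. The equation $f=y^m\bar g$ on $Y$ gives $\psi^*\Theta=\Div y+\frac1m\psi^*Q$. So $s=y\bar g$, viewed as a rational section of $\psi^*\cM^{-1}$, has divisor
\[ \Div y+\psi^*Q-\psi^*\fl\Theta=\psi^*\Xi,\qquad\Xi=(\Theta-\fl\Theta)+\bigl(1-\tfrac1m\bigr)Q . \]
This is effective, so $s$ is a map $\psi^*\cM\to\OO_Y$.

The divisor $\Xi$ does not contain $N_0$. Its restriction $\Xi_0$ to $N_0$ has simple normal crossing support $D_0$ and coefficients less than one. Since $\Div(s|_Z)=h^*\Xi_0$ is integral, we get
\[ \Div(s|_Z)\le h^*D_0-(h^*D_0)_\red\le K_{Z/N_0}. \]
The last inequality holds because logarithmic forms pull back to logarithmic forms. Therefore the canonical section of $\omega_{Z/N_0}$ is divisible by $s|_Z$. With the trace map we obtain
\[ \cM|_{N_0}\xrightarrow{\ s\ }Rh_*\OO_Z\to\cM|_{N_0}\otimes Rh_*\omega_{Z/N_0}\to\cM|_{N_0}. \]
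This endomorphism of a line bundle is generically, and hence everywhere, multiplication by $m$. So the first arrow is injective on cohomology.

\emph{Step 5: conclusion.}
Let $x\in H^i(A',\cL)$, and let $\kappa$ generate $H^{r-1}(\PP^{r-1},\OO(-r))$. Put
\[ \xi=s\cdot\psi^*(x\boxtimes\kappa)\in H^{i+r-1}(Y,\OO). \]
Choose $\zeta\ne1$ in $\mu_m(k)$. It acts trivially on $N$ and multiplies $y$ by $\zeta$, so $\zeta^*\xi=\zeta\xi$.

The inclusion $Z\to Y$ and its composite with $\zeta$ become equal in $X$. Theorem~\ref{thm:lift} gives $\zeta\xi|_Z=\xi|_Z$, and so $\xi|_Z=0$. By Step 4 we get $x|_E\boxtimes\kappa=0$. Hence $x|_E=0$ by the K\"unneth formula.
\end{proof}

\subsection{The vanishing theorem}

\begin{thm}\label{thm:local}
Let $\pi\colon A'\to A$ be a projective birational morphism of smooth varieties. Let $\Theta$ be an effective $\Q$-divisor on $A'$ such that $\Supp\Theta\cup\Exc\pi$ has simple normal crossings, $-\Theta$ is $\pi$-nef, and $\fl\Theta\le K_{A'/A}$. Then
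\[ R\pi_*\OO_{A'}(\fl\Theta)=\OO_A=R\pi_*\OO_{A'}(K_{A'/A}-\fl\Theta). \]
\end{thm}

\begin{proof}
The two equalities are Grothendieck dual, so we prove the first. We may assume that $A$ is affine. Since $\fl\Theta$ is effective and exceptional, only the vanishing of higher cohomology is in question.

Write $\Supp\Theta\cup\Exc\pi=\bigcup D_l$. Call an integral divisor $G=\sum g_lD_l$ \emph{admissible} if $0\le G\le K_{A'/A}$, and there are real numbers $\theta_l$ with $g_l<\theta_l<g_l+1$ such that $-\sum\theta_lD_l$ is $\pi$-ample. As $A$ is smooth, there is an effective exceptional divisor whose negative is $\pi$-ample. Adding a small multiple of it to $\Theta$ and perturbing shows that $\fl\Theta$ is admissible.

We prove $H^i(A',\OO(G))=0$ for $i>0$ and all admissible $G$, by induction on $\sum g_l$. The case $G=0$ is Theorem~\ref{thm:CR}.

Let $G\ne0$. The conditions on the $\theta_l$ are open. So we may assume that $c=\max g_l/\theta_l$ is attained at exactly one component $E$. Then $c\sum\theta_lD_l$ has round-down $G$, and its only integral coefficient is the one at $E$. Decreasing $c$ slightly shows that $G-E$ is admissible.

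Fix a prime $\ell\ne p$. Move the non-integral coefficients of $c\sum\theta_lD_l$ slightly, so that they lie in $\Z[1/\ell]$, and call the result $\Theta'$. For $m$ a large power of $\ell$, the divisor $-m\Theta'$ is very ample. By Bertini's theorem it has a section $f\in\OO(A)$ with
\[ \pi^*\Div f=m\Theta'+H, \]
where $H$ is smooth and $H+\sum D_l$ is a reduced simple normal crossing divisor. Then $\fl{\frac1m\pi^*\Div f}=G$, and Proposition~\ref{prop:one} applies to $f$, $m$ and $E$. It shows that
\[ H^i(A',\OO(G-E))\to H^i(A',\OO(G)) \]
is surjective. The source vanishes by induction.
\end{proof}

\section{Special cases}\label{sec:special}

\subsection{Local complete intersections}

Let $X$ be a reduced local complete intersection of pure codimension $c\ge1$ in a smooth variety $A$. Let $E$ be a prime divisor on a normal variety birational over a component of $X$. Write $a(E;X)$ for one plus the order along $E$ of a local generator of $\omega_X$. Then $X$ is \emph{semi-log canonical} if $a(E;X)\ge0$ for all $E$. It is \emph{canonical} if it is a normal variety and $a(E;X)\ge1$ for all $E$.

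These numbers are the Mather--Jacobian log discrepancies of $X$. We use inversion of adjunction in arbitrary characteristic \cite[\S3]{IR}: for a nowhere dense closed subset $W\subset X$, the minimal log discrepancies along $W$ of $X$ and of the pair $(A,I_X^c)$ coincide.

\begin{defn}\label{defn:res}
A \emph{log resolution} of $(A,X)$ is a projective birational morphism $\pi\colon A'\to A$ with $A'$ smooth, such that $I_X\OO_{A'}=\OO(-F)$ is invertible and $\Supp F\cup\Exc\pi$ has simple normal crossings. It is \emph{strict} if there is a nowhere dense closed subscheme $W\subset X$ such that $I_W\OO_{A'}$ is invertible and $\pi$ is the blow-up of $X$ over $A\setminus W$.
\end{defn}

Under (RS) one obtains a strict log resolution by resolving the blow-up of $I_XI_W$, with $W$ the singular locus of $X$.

\begin{thm}\label{thm:lci}
Let $\pi$ be a log resolution of $(A,X)$.
\begin{enumerate}
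\item If $X$ is semi-log canonical, then $\OO_X\to R\pi_*\OO_{F_\red}$ is an isomorphism.
\item If $X$ is canonical and $\pi$ is strict, then every proper birational morphism $g\colon Y\to X$ from a smooth variety satisfies $Rg_*\OO_Y=\OO_X$ and $Rg_*\omega_Y=\omega_X$.
\end{enumerate}
\end{thm}

\begin{proof}
We may assume $I_X=(f_1,\dots,f_c)$. In case (1) put $P=F_\red$. In case (2) let $P$ be the unique component of $F$ dominating $X$. It has multiplicity one in $F$ and multiplicity $c-1$ in $K_{A'/A}$. In both cases inversion of adjunction gives
\[ cF-P\le K_{A'/A}. \]
Here we also use that $X$ is generically smooth, to treat divisors dominating a component of $X$.

For $1\le j\le c$ and small rational $\eta>0$, put $\Theta_j=(j-\eta)F$ in case (1). In case (2) write $I_W\OO_{A'}=\OO(-F_W)$, so that $F_W$ has the same support as $F-P$. Choose $b$ with $bF_W\ge F-P$, and put $\Theta_j=(j-\eta)F+\eta bF_W$. In both cases $-\Theta_j$ is $\pi$-nef and $\fl{\Theta_j}=jF-P$. So Theorem~\ref{thm:local} gives
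\[ R\pi_*\OO(jF-P)=\OO_A\qquad(1\le j\le c). \]

The $f_l$ generate $\OO(-F)$, so their Koszul complex gives an exact sequence
\[ 0\to\OO(cF-P)\to\dots\to\OO(2F-P)^{\binom c2}\to\OO(F-P)^c\to\OO(-P)\to0 . \]
Hence $R\pi_*\OO(-P)$ is computed by the Koszul resolution of $I_X$ on $A$. Together with $R\pi_*\OO_{A'}=\OO_A$, this yields $R\pi_*\OO_P=\OO_X$. This proves (1).

In case (2), the smooth varieties $P$ and $Y\times\PP^{c-1}$ are proper and birational over $X$. By Theorem~\ref{thm:CR}, $R^ig_*\OO_Y=0$ for $i>0$. As $X$ is normal, $Rg_*\OO_Y=\OO_X$. The statement for $\omega$ follows by duality.
\end{proof}

Conversely, $g_*\omega_Y=\omega_X$ implies that $X$ is canonical. So part (2) characterises the local complete intersections with rational singularities.

Now assume (RS), and let $\alpha$ be the morphism from the $\cdh$-site to the Zariski site. The blow-up formula for Hodge cohomology then gives $R\alpha_*\Omega^n_\cdh=\Omega^n$ on smooth varieties; see \cite[\S3]{CHSW}, and \cite[Thm.~4.7]{Gei} for the eh-topology. By Mayer--Vietoris for closed covers, $R\alpha_*\OO_\cdh=\OO$ on reduced simple normal crossing divisors too.

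\begin{cor}\label{cor:cdh}
Assume \textup{(RS)}, and let $X$ be a reduced local complete intersection of pure dimension $d$.
\begin{enumerate}
\item The map $\OO_X\to R\alpha_*\OO_\cdh$ is an isomorphism if and only if $X$ is semi-log canonical.
\item If $X$ is canonical, then $R\alpha_*\Omega^d_\cdh=\omega_X$.
\end{enumerate}
\end{cor}

\begin{proof}
(1) Locally choose $X\subset A$ and a log resolution that is an isomorphism outside $X$. Its abstract blow-up square gives $R\alpha_*\OO_\cdh=R\pi_*\OO_{F_\red}$ on $X$. So Theorem~\ref{thm:lci}(1) gives one direction.

For the other, let $E$ be a divisor over $X$. Choose a resolution $g\colon Y\to X$ on which $E$ appears. We can arrange that $g$ is an isomorphism outside a nowhere dense closed subset whose reduced preimage $D$ is a simple normal crossing divisor containing $E$. The abstract blow-up square gives a map
\[ Rg_*\OO_Y(-D)\to R\alpha_*\OO_\cdh=\OO_X, \]
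which is generically the identity. Its dual is an inclusion $\omega_X\subset g_*\omega_Y(D)$. Hence $a(E;X)\ge0$.

(2) By resolution and induction on the dimension, $\Omega^d$ has no $\cdh$-cohomology on schemes of dimension less than $d$. Thus $R\alpha_*\Omega^d_\cdh=Rg_*\omega_Y$, and Theorem~\ref{thm:lci}(2) applies.
\end{proof}

\subsection{Projective space}

\begin{thm}\label{thm:proj}
Let $\pi\colon Y\to\PP^n$ be projective and birational with $Y$ smooth, and let $H$ be the pullback of a hyperplane. Let $\Theta\ge0$ be a $\Q$-divisor such that $\Supp\Theta\cup\Exc\pi$ has simple normal crossings and $dH-\Theta$ is nef for some rational $d\ge0$. Then $H^i(Y,\OO(\fl\Theta-jH))=0$ for all $i$ and all integers $j$ with $d<j\le n$.
\end{thm}

\begin{proof}
Let $N$ be the total space of $\OO(-H)$, with zero section $E$. It is projective and birational over $\A^{n+1}$. We grade by the scaling action, so that coordinates have weight one. We also write $\Theta$ for its pullback to $N$. Put
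\[ \gamma=j+\tfrac12,\qquad\beta=\frac{\gamma}{\gamma-j+d},\qquad\Theta_1=\beta(dE+\Theta),\qquad\Theta_2=\gamma E . \]
Both $-\Theta_1$ and $-\Theta_2$ are nef over $\A^{n+1}$. One checks that $\beta>1$, that $\beta d<j$, and that
\begin{equation}\label{eq:convex}
jE+\Theta=\beta^{-1}\Theta_1+(1-\beta^{-1})\Theta_2 .
\end{equation}

Blow up strata to obtain $\mu\colon N'\to N$ on which the positive and negative parts of $\Theta_1-\Theta_2$ are disjoint. We suppress $\mu^*$ from the notation. Let $\Theta_-$ and $\Theta_+$ be the coefficientwise minimum and maximum of $\Theta_1$ and $\Theta_2$ on $N'$. Near each point these are $\Theta_1$ and $\Theta_2$ in some order. So there is an exact sequence
\[ 0\to\OO(\fl{\Theta_-})\to\OO(\fl{\Theta_1})\oplus\OO(\fl{\Theta_2})\to\OO(\fl{\Theta_+})\to0 . \]

The effective divisors $\Theta_1-\Theta_-$ and $\Theta_2-\Theta_-$ are disjoint, so no curve lies in both. Hence $-\Theta_-$ is nef over $\A^{n+1}$. Moreover $\Theta_-\le\Theta_2$, and $\fl{\Theta_2}\le K_{N'/\A^{n+1}}$ because $\gamma<n+1$. By Theorem~\ref{thm:local}, the cohomology of $\OO(\fl{\Theta_-})$ and of $\OO(\fl{\Theta_2})$ is the polynomial ring. It has no part of weight $-j$.

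The sheaves $\OO(\fl{\Theta_1})$ and $\OO(\fl{\Theta_+})$ have no higher direct images under $\mu$. This is Demazure vanishing \cite[\S\S9.1--9.3]{CLS}. Indeed, in local toric coordinates the coefficients of both divisors are given by a maximum of linear functions, so the sets that compute the graded pieces of cohomology are convex. As $N\to Y$ is affine, it remains to find the weight $-j$ parts of the direct images on $Y$.

A rational function of weight $-j$ is a rational section $s$ of $\OO(-jH)$, and its divisor on $N$ is $\Div s-jE$. Since $\beta d<j$, none of these is a section of $\OO(\fl{\Theta_1})$.

We claim that $s$ is a section of $\OO(\fl{\Theta_+})$ exactly when $\Div s+\Theta\ge0$. The condition is sufficient by \eqref{eq:convex}. It is clearly necessary along prime divisors outside $\Supp\Theta$. For a component $B$ of $\Theta$, the divisor $\Theta_1-\Theta_2$ has opposite signs along $B$ and $E$. So $N'$ contains the toric divisor over $B\cap E$ along which $\Theta_1$ and $\Theta_2$ agree. There both agree with $jE+\Theta$, which gives the condition along $B$.

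Thus the weight $-j$ part of $H^i(N',\OO(\fl{\Theta_+}))$ is $H^i(Y,\OO(\fl\Theta-jH))$. It vanishes by the long exact sequence.
\end{proof}

\begin{cor}\label{cor:CW}
Let $Z\subset\PP^n$ be a hypersurface of degree at most $n$, and let $\pi$ be a log resolution. Then $R\Gamma(\pi^{-1}(Z)_\red,\OO)=k$. Under \textup{(RS)}, we have $R\Gamma_\cdh(Z,\OO)=k$ for every closed subscheme $Z\subset\PP^n$ cut out by forms whose degrees add up to at most $n$.
\end{cor}

\begin{proof}
Apply Theorem~\ref{thm:proj} with $j=\deg Z$ and $\Theta=(1-\eta)\pi^*Z$ for small $\eta>0$. It shows that $\OO(-\pi^{-1}(Z)_\red)$ has no cohomology. This gives the first claim, and also the second for hypersurfaces.

Now let $Z=Z'\cap Z_1\cap Z_2$, where $Z_1,Z_2$ are two of the defining hypersurfaces and $Z'$ is the intersection of the others. By induction on the number of equations, the claim holds for $Z'\cap Z_1$, for $Z'\cap Z_2$, and for their union $Z'\cap(Z_1\cup Z_2)$. Mayer--Vietoris gives it for $Z$.
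\end{proof}

\begin{rem}\label{rem:sharp}
Neither the bound on $j$ in Theorem~\ref{thm:proj} nor the bound on $\fl\Theta$ in Theorem~\ref{thm:local} can be omitted. This is seen in the example of Cascini and Tanaka \cite{CT}. Let $p=2$, let $Y$ be the blow-up of the seven $\F_2$-points of $\PP^2$, and let $\Theta$ be $\frac23$ times the pullback of the seven $\F_2$-lines. Take $d=\frac{14}3$ and $j=5$. Then $\fl\Theta-5H$ is Serre dual to $2H-\sum E_l$, which has Euler characteristic $-1$.

The same non-zero $H^1$ is a direct summand of $R^1\pi_*\OO(K_{A'/A}-\fl{\pi^*\Delta})$. Here $A=\A^3$, the variety $A'$ is the total space of $\OO(-H)$, and $\Delta$ is $\frac23$ times the union of the seven $\F_2$-planes through the origin.
\end{rem}

\section{Future directions}\label{sec:future}

\subsection{Beyond complete intersections}

The complete intersection hypothesis enters Theorem~\ref{thm:lift} only through Proposition~\ref{prop:hartogs}, where it turns codimension into depth. We prove nothing about general klt or strongly $F$-regular singularities, and by \cite{Tot} some hypothesis beyond discrepancies is needed.

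\begin{ques}
Does the conclusion of Proposition~\ref{prop:hartogs} hold for strongly $F$-regular varieties?
\end{ques}

\subsection{Forms of intermediate degree}

Corollary~\ref{cor:cdh} treats $\Omega^0$ and $\Omega^d$. Schemes with a $p$-basis of one element carry no forms of degree two, so for $\Omega^n$ one has to allow larger $p$-bases.

\begin{ques}
Is cohomological $\cdh$-descent for $\Omega^n$ on a local complete intersection controlled by jets in $n+1$ variables?
\end{ques}

\begin{thebibliography}{CHSW08}

\bibitem[ABL22]{ABL} E.~Arvidsson, F.~Bernasconi and J.~Lacini, \emph{On the Kawamata--Viehweg vanishing theorem for log del Pezzo surfaces in positive characteristic}, Compos. Math. 158 (2022).

\bibitem[BBE07]{BBE} P.~Berthelot, S.~Bloch and H.~Esnault, \emph{On Witt vector cohomology for singular varieties}, Compos. Math. 143 (2007).

\bibitem[Bha12]{Bha} B.~Bhatt, \emph{Derived splinters in positive characteristic}, Compos. Math. 148 (2012).

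\bibitem[BKR25]{BKR} J.~Baudin, T.~Kawakami and L.~R\"osler, \emph{On Grauert--Riemenschneider vanishing on Cohen--Macaulay schemes of klt-type}, preprint (2025).

\bibitem[BM21]{BM} B.~Bhatt and A.~Mathew, \emph{The arc-topology}, Duke Math. J. 170 (2021).

\bibitem[BS22]{BS} B.~Bhatt and P.~Scholze, \emph{Prisms and prismatic cohomology}, Ann. of Math. 196 (2022).

\bibitem[CHSW08]{CHSW} G.~Corti\~nas, C.~Haesemeyer, M.~Schlichting and C.~Weibel, \emph{Cyclic homology, cdh-cohomology and negative $K$-theory}, Ann. of Math. 167 (2008).

\bibitem[CLS11]{CLS} D.~Cox, J.~Little and H.~Schenck, \emph{Toric varieties}, Grad. Stud. Math. 124, Amer. Math. Soc., 2011.

\bibitem[CR11]{CR} A.~Chatzistamatiou and K.~R\"ulling, \emph{Higher direct images of the structure sheaf in positive characteristic}, Algebra Number Theory 5 (2011).

\bibitem[CT18]{CT} P.~Cascini and H.~Tanaka, \emph{Smooth rational surfaces violating Kawamata--Viehweg vanishing}, Eur. J. Math. 4 (2018).

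\bibitem[DD90]{DD} P.~Deligne and A.~Dimca, \emph{Filtrations de Hodge et par l'ordre du p\^ole pour les hypersurfaces singuli\`eres}, Ann. Sci. \'Ecole Norm. Sup. 23 (1990).

\bibitem[Elk81]{Elk} R.~Elkik, \emph{Rationalit\'e des singularit\'es canoniques}, Invent. Math. 64 (1981).

\bibitem[ELW15]{ELW} H.~Esnault, M.~Levine and O.~Wittenberg, \emph{Index of varieties over Henselian fields and Euler characteristics of coherent sheaves}, J. Algebraic Geom. 24 (2015).

\bibitem[ENS92]{ENS} H.~Esnault, M.~Nori and V.~Srinivas, \emph{Hodge type of projective varieties of low degree}, Math. Ann. 293 (1992).

\bibitem[Gei06]{Gei} T.~Geisser, \emph{Arithmetic cohomology over finite fields and special values of $\zeta$-functions}, Duke Math. J. 133 (2006).

\bibitem[Gow05]{Gow} R.~Goward, \emph{A simple algorithm for principalization of monomial ideals}, Trans. Amer. Math. Soc. 357 (2005).

\bibitem[HK18]{HK} A.~Huber and S.~Kelly, \emph{Differential forms in positive characteristic II: cdh-descent via functorial Riemann--Zariski spaces}, Algebra Number Theory 12 (2018), arXiv:1706.05244.

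\bibitem[HW19]{HW} C.~Hacon and J.~Witaszek, \emph{On the rationality of Kawamata log terminal singularities in positive characteristic}, Algebr. Geom. 6 (2019).

\bibitem[IR17]{IR} S.~Ishii and A.~Reguera, \emph{Singularities in arbitrary characteristic via jet schemes}, in: Hodge theory and $L^2$-analysis (2017), 419--449, arXiv:1510.05210.

\bibitem[Ish26]{Ish} S.~Ishii, \emph{Kawamata--Viehweg and Lipman's vanishings for sequences of blow-ups at regular closed points}, arXiv:2610.26518.

\bibitem[JS26]{JS} \emph{Report on the first Jane Street Math+AI Workshop}, arXiv:2612.50916.

\bibitem[Kat86]{Kat} K.~Kato, \emph{Duality theories for the $p$-primary \'etale cohomology I}, in: Algebraic and topological theories, Kinokuniya, 1986.

\bibitem[Kaw26]{Kaw} T.~Kawakami, \emph{Local vanishing for $F$-pure threefolds}, arXiv:2604.14760.

\bibitem[KK10]{KK} J.~Koll\'ar and S.~Kov\'acs, \emph{Log canonical singularities are Du Bois}, J. Amer. Math. Soc. 23 (2010).

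\bibitem[Mus01]{Mus} M.~Musta\c{t}\u{a}, \emph{Jet schemes of locally complete intersection canonical singularities}, Invent. Math. 145 (2001).

\bibitem[Put82]{Put} M.~van der Put, \emph{Cohomology on affinoid spaces}, Compos. Math. 45 (1982).

\bibitem[Sch07]{Sch} K.~Schwede, \emph{A simple characterization of Du Bois singularities}, Compos. Math. 143 (2007).

\bibitem[Stacks]{Stacks} The Stacks Project Authors, \emph{The Stacks Project}.

\bibitem[Tem10]{Tem} M.~Temkin, \emph{Stable modification of relative curves}, J. Algebraic Geom. 19 (2010).

\bibitem[Tot19]{Tot} B.~Totaro, \emph{The failure of Kodaira vanishing for Fano varieties, and terminal singularities that are not Cohen--Macaulay}, J. Algebraic Geom. 28 (2019).

\bibitem[Zha26]{Zha} B.~Zhang, \emph{Categorical motivic integration}, arXiv:2612.26371.

\bibitem[Zhu17]{Zhu} Z.~Zhu, \emph{Log canonical thresholds in positive characteristic}, Math. Z. 287 (2017), arXiv:1308.5445.

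\end{thebibliography}

\end{document}
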